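\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,enumitem}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title{On Lyapunov's instability theorem for tame maps and hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that linear exponential instability implies nonlinear
exponential instability, at any rate below the linear one, for a class
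of maps in Banach spaces that need not be Fr\'echet differentiable. We
assume a H\"older estimate on the linearization error in a weak norm and
a tame bound in a strong norm. No spectral gap, eigenvalue or compactness
is required. It follows that Lyapunov's instability theorem holds in
$H^s$, $s>d/2+1$, for all smooth quasilinear symmetric hyperbolic
systems, and for the incompressible Euler equations in any dimension. We
also show that the theorem fails in the energy norm. An explicit strictly
hyperbolic system on the circle has one simple unstable eigenvalue and
an otherwise stable spectrum, yet all its smooth solutions with data
small in $L^2$ remain small and decay exponentially in $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

Lyapunov's first method decides the stability of an equilibrium by
looking at the spectrum of the linearized equation. Its extension to
infinite dimensions is well understood when the solution map is smooth,
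as it is for semilinear parabolic equations \cite{DK,He}. The equations
of inviscid continuum mechanics are not of this kind. Their nonlinear
terms lose a derivative, their solution maps are in general not
Fr\'echet differentiable, and their linearizations have essential
spectrum which depends on the norm and often has no gaps.

Gallay, Texier and Zumbrun \cite{GTZ} asked under what general
conditions linear exponential instability of a map implies nonlinear
instability. They singled out two situations not covered by the
classical theory: maps that are merely Fr\'echet differentiable, and
maps that are only G\^ateaux differentiable, such as the solution maps
of hyperbolic equations. In the first situation, Rodrigues and
Sol\`a-Morales \cite{RS1} have since found a counterexample. In the
second, the examples in \cite{GTZ} show that the nonlinearity can
stabilize the equilibrium, and suggest that no general instability
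theorem should be expected.

We show here that there is such a theorem. It holds for every symmetric
hyperbolic system, in the Sobolev spaces of the classical Cauchy theory.
We also show that in the energy norm nonlinear stabilization does occur,
even under the most favorable spectral assumptions.

\subsection{Formulation of the problem}

Let $B$ be a real Banach space, let $V=\{u\in B : |u|_B\le a\}$ for some
$a>0$, and let $\cF:V\to B$ satisfy $\cF(0)=0$. We study the recursion
\begin{equation}\label{de}
 u_{n+1}\,=\,\cF(u_n)\,,\qquad n\ge0\,,
\end{equation}
whose orbits are defined until they leave $V$. We write $L$ for the
linearization of $\cF$ at the origin, and
$r(L)=\lim|L^n|_{B\to B}^{1/n}$ for its spectral radius in $B$. The
following terminology is that of \cite{GTZ}.

\begin{definition}\label{def:ins}
Let $\rho>1$. The origin is \emph{exponentially unstable at rate $\rho$}
if, for some $\e\in(0,a]$ and $C>0$, there are arbitrarily small
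$u_0\ne0$ whose orbits satisfy $|u_n|_B\ge C\rho^n|u_0|_B$ as long as
they have not left the closed ball of radius $\e$.
\end{definition}

Such orbits leave the ball within a time of order $|\ln|u_0|_B|$, so the
origin is unstable in the sense of Lyapunov. The notion is unchanged if
the norm is replaced by an equivalent one. Our question is the following.

\begin{problem}\label{prob}
{\em Let $\cF$ be the time-one map of a hyperbolic system with smooth
coefficients, near a steady or periodic solution. In which norms does
$r(L)>1$ imply nonlinear instability?}
\end{problem}

\subsection{Earlier results}

The known results fall into three groups.

\smallskip
(1) \emph{Differentiable maps.} If $\cF$ is Fr\'echet differentiable and
$r(L)>1$, the origin is unstable when the spectrum of $L$ misses a circle
of radius $\rho\in[1,r(L))$. By the theorem of Rutman, Daleckii and Henry
\cite{DK,He}, it is also unstable when
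$|\cF(u)-Lu|_B=O(|u|_B^{1+p})$ for some $p>0$; see also \cite{SS}. For
normal operators a Dini condition suffices \cite{GTZ}. In general $C^1$
regularity is not enough \cite{RS1,RS2}; see \cite{Sl} for an earlier
nonautonomous example.

\smallskip
(2) \emph{G\^ateaux differentiable maps.} Several such maps with
$r(L)>1$ and a stable fixed point are constructed in \cite{GTZ}. One of
them is the solution map of a scalar conservation law, restricted to a
cone of monotone functions with the supremum norm.

\smallskip
(3) \emph{Equations with loss of derivatives.} Friedlander, Strauss and
Vishik \cite{FSV} proved nonlinear instability in $H^s$ for the Euler
equations under a spectral gap condition. For planar flows with an
unstable eigenvalue, instability holds in weaker norms
\cite{Gr,BGS,VF,Li}, and Koch \cite{Ko} used the growth of small scales
to prove instability in H\"older norms. Unstable manifolds have been
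constructed for the Euler equations \cite{LZ,LWZ} and for a large class
of quasilinear equations \cite{SZ}, assuming an exponential dichotomy.
These results use a spectral gap, a dominant eigenvalue, or special
features of the equation. We know of no earlier result that covers a
general class of quasilinear hyperbolic systems under the sole assumption
$r(L)>1$.

\subsection{Main results}

Let $Z\subset Y$ be real Banach spaces with $|u|_Y\le|u|_Z$. One should
think of $Y=L^2$ and of $Z$ as a Sobolev space of high order. Fix
$0<\sigma<1$ and $1\le q\le\infty$. For $u\in Y$, $t>0$ and integers
$k\ge0$, set
\[
 K(t,u)\,=\,\inf_{z\in Z}\bigl(|u-z|_Y+t|z|_Z\bigr)\,,\qquad
 \kappa_k(u)\,=\,2^{\sigma k}K(2^{-k},u)\,.
\]
The phase space is the real interpolation space $B=(Y,Z)_{\sigma,q}$,
see \cite{BL}, with the norm
\[
 |u|_B\,=\,\bigl|(\kappa_k(u))_{k\ge0}\bigr|_{\ell^q}\,.
\]

\begin{definition}\label{def:tame}
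The map $\cF:V\to B$, with $\cF(0)=0$, is \emph{tame} if there exist
$M>0$, $p\in(0,1]$, and linear operators $L_u:Y\to Y$, $u\in V$, of norm
at most $M$, such that
\begin{align}
 |\cF(v)-\cF(u)-L_u(v-u)|_Y\,&\le\,M|v-u|_Y^{1+p}
   &&\text{for all }u,v\in V\,,\label{T1}\\
 \cF(u)\in Z\quad\text{and}\quad|\cF(u)|_Z\,&\le\,M|u|_Z
   &&\text{for all }u\in V\cap Z\,.\label{T2}
\end{align}
The linearization of $\cF$ at the origin is $L=L_0$.
\end{definition}

For a quasilinear equation, \eqref{T1} comes from the energy estimate for
the difference of two solutions, and \eqref{T2} from propagation of
regularity. If $Y=Z$, every $C^{1,p}$ map is tame. In general the
definition provides no superlinear bound on $|\cF(u)-Lu|_B$.

Besides $r(L)$, we consider the nonlinear spectral radius
\begin{equation}\label{rF}
 r(\cF)\,=\,\lim_{m\to\infty}\Lambda_m^{1/m}\,,\qquad
 \Lambda_m\,=\,\limsup_{|u|_B\to0}\frac{|\cF^m(u)|_B}{|u|_B}\,.
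\end{equation}
It involves only finite-time behavior at vanishing amplitude, and equals
$r(L)$ if $\cF$ is Fr\'echet differentiable.

\begin{theorem}\label{thm:main}
Let $\cF$ be tame. Then $L$ is bounded on $B$, the limit \eqref{rF}
exists, and $r(\cF)\ge r(L)$. Moreover:
\begin{enumerate}[label={\rm(\alph*)},leftmargin=25pt]
\item The origin is exponentially unstable at every rate $\rho$ with
$1<\rho<r(\cF)$. In particular, if $r(L)>1$, it is exponentially unstable
at every rate $\rho\in(1,r(L))$.
\item The origin is not exponentially unstable at any rate
$\rho>\max(1,r(\cF))$, and it is exponentially stable if $r(\cF)<1$.
\end{enumerate}
\end{theorem}

Our main application concerns systems
\begin{equation}\label{hyp}
 A_0(t,x,u)\partial_tu+\sum_{j=1}^dA_j(t,x,u)\partial_ju\,=\,f(t,x,u)\,,
 \qquad x\in\R^d\text{ or }\T^d\,,
\end{equation}
for a vector-valued unknown $u$. We assume that, for $|u|\le1$, the
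coefficients are smooth, bounded together with all their derivatives, and
$1$-periodic in $t$, that the matrices $A_j$ are symmetric, that $A_0$ is
uniformly positive definite, and that $f(t,x,0)=0$. This is the equation
for perturbations of a smooth steady or time-periodic solution of a
symmetric hyperbolic system. It includes compressible gas dynamics and
magnetohydrodynamics away from vacuum. Nothing is assumed about the
multiplicity of the characteristics.

We also consider the incompressible Euler equations in $\Omega=\T^d$, or
in a smooth bounded domain $\Omega\subset\R^d$ with the slip boundary
condition, for any $d\ge2$. If $U$ is a smooth steady or $1$-periodic
solution and $\Pi$ is the Leray projector, the perturbations $u=\Pi u$
satisfy
\begin{equation}\label{euler}
 \partial_tu+\Pi\bigl(U\cdot\nabla u+u\cdot\nabla U+u\cdot\nabla u\bigr)
 \,=\,0\,.
\end{equation}

\begin{theorem}\label{thm:pde}
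Consider \eqref{hyp} or \eqref{euler} in $H^s$ with $s>d/2+1$, where $s$
is an integer if the domain has a boundary. Then the time-one map is
tame. Consequently, if the time-one map $L$ of the linearized equation
has spectral radius $r(L)>1$ in $H^s$, the zero solution is exponentially
unstable in $H^s$ at every rate $\rho\in(1,r(L))$.
\end{theorem}

The unstable solutions exist in $H^s$ until after they have left a fixed
ball, so the conclusion does not rest on a loss of existence.

It would be preferable to detect instability in the energy norm. For
perfect fluids this question is emphasized in \cite{Yu,LZ}, and one may
expect that an isolated unstable eigenvalue with a smooth eigenfunction
is enough. For general hyperbolic systems this is false. Let
$\lambda=1/64$, and consider on $\T=\R/2\pi\Z$ the strictly hyperbolic
system
\begin{equation}\label{ex}
 \begin{aligned}
 \partial_tv_\pm\pm2\partial_xv_\pm\,&=\,-(\lambda+w^4)v_\pm+2\lambda v_\mp\,,\\
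 \partial_tw-(\sin x)\partial_xw\,&=\,
   \bigl(\tfrac12\cos x-\tfrac18\bigr)w+v_+^2+v_-^2\,,
 \end{aligned}
\end{equation}
for the unknown $u=(v_+,v_-,w)$.

\begin{theorem}\label{thm:ex}
The linearization of \eqref{ex} at $u=0$ has the solution
$e^{\lambda t}(1,1,0)$. The orthogonal complement of $(1,1,0)$ in $L^2$
is invariant, and the linearized semigroup restricted to it has norm
$O(e^{-\lambda t})$. Nevertheless, every smooth initial datum gives a
global smooth solution of \eqref{ex} for $t\ge0$, and if
$|u(0)|_{L^2}\le1$, then
\begin{equation}\label{decay}
 |u(t)|_{L^2}\,\le\,C\,|u(0)|_{L^2}^{1/4}\,e^{-t/64}\qquad
 \text{for all }t\ge0\,,
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

In contrast with the hyperbolic example of \cite{GTZ}, there is a
spectral gap, and the data are not confined to a cone. By
Theorem~\ref{thm:pde}, the same equilibrium is unstable in $H^s$ for all
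$s>3/2$.

\subsection{Conclusion}

For the class \eqref{hyp}, the answer to Problem~\ref{prob} is positive
in $H^s$ for every $s>d/2+1$, and negative in $L^2$. Since
\eqref{decay} applies in particular to data that are small in every
Sobolev space, the instability in Theorem~\ref{thm:pde} cannot in general
be measured in $L^2$.

For differentiable maps, Lyapunov's stability theorem always holds while
his instability theorem can fail. For hyperbolic systems in $H^s$ it is
the other way around: Section~\ref{sec:app} gives a system with
$r(L)<1<r(\cF)$. A related failure of linearized stability, caused by
boundary conditions, is due to Coron and Nguyen \cite{CN}.

We do not know whether the rate $\rho=r(L)$ is always attained in
Theorem~\ref{thm:main}. Nor do our results decide the question of $L^2$
instability for the three-dimensional Euler equations.

\subsection{Further comments}

The difficulty in Theorem~\ref{thm:main} is that, at high frequencies,
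$\cF(u)-Lu$ is as large as $u$ in $B$, however small $u$ is. Worse, the
growth of short waves near the equilibrium is not controlled by $L$, as
the example of Section~\ref{sec:app} shows. We obtain the missing bound
from the very assumption that we wish to contradict. A short wave of
fixed size in $B$ is tiny in $Y$, so it evolves linearly on top of the
longer waves. If no orbit escapes quickly, short waves must therefore
grow slowly around \emph{every} small orbit. This shows that $L^m$ is a
good approximation of $\cF^m$ in $B$ when $m$ is a small multiple of
$|\ln|u|_B|$, although $L$ is not a good approximation of $\cF$.

Several ingredients come from elsewhere. Applying the $K$-functional to
nonlinear maps goes back to Lions, Peetre and Tartar \cite{Ta}. The pair
of a weak Lipschitz bound and a tame bound is the framework of
\cite{ABITZ}, where it gives continuity of the flow. That small scales
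can produce instability in strong norms is known from \cite{Ko}. Time
steps of logarithmic length are reminiscent of the perturbation theory of
Keller and Liverani \cite{KL}, and Proposition~\ref{prop:radius} adapts
the approximate eigenvector argument of \cite{DK,He}. The example
\eqref{ex} shares with \cite{GTZ} the use of a contracting characteristic
flow, and with \cite{RS1} the principle that the nonlinearity needs only
to act within a logarithmic time.

\section{Elementary properties of tame maps}\label{sec:tame}

Each $\kappa_k$ is a norm on $Y$, and
\[
 \kappa_k(u)\le2^{\sigma k}|u|_Y\,,\qquad
 \kappa_k(z)\le2^{-(1-\sigma)k}|z|_Z\,,\qquad
 |u|_Y=\kappa_0(u)\le|u|_B\,.
\]
The function $K(t,u)$ is nondecreasing in $t$, and $K(t,u)/t$ is
nonincreasing. Decreasing $a$ and then increasing $M$, we assume from now
on that $a\le1/2$, that $M\ge2$, and, by \eqref{T1}, that
\begin{equation}\label{lip}
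 |\cF(v)-\cF(u)|_Y\,\le\,M|v-u|_Y\qquad\text{for all }u,v\in V\,.
\end{equation}

The first lemma replaces a frequency cutoff.

\begin{lemma}\label{lem:cut}
For $u\in B$ and $k\ge0$ there exists $z_k\in Z$ such that
\begin{equation}\label{cut}
 |u-z_k|_Y\le2K(2^{-k},u)\,,\qquad|z_k|_Z\le2^{k+1}K(2^{-k},u)\,,
\end{equation}
and $\kappa_j(z_k)\le3\kappa_j(u)$ for all $j\ge0$. In particular
$|z_k|_B\le3|u|_B$.
\end{lemma}

\begin{proof}
The bounds \eqref{cut} follow from the definition of $K$. If $j\le k$,
then $K(2^{-j},z_k)\le K(2^{-j},u)+|u-z_k|_Y\le3K(2^{-j},u)$. If
$j\ge k$, then
$K(2^{-j},z_k)\le2^{k+1-j}K(2^{-k},u)\le2K(2^{-j},u)$.
\end{proof}

\begin{lemma}\label{lem:iter}
Assume that the orbits $(u_n)$, $(v_n)$ of $u$ and $v$ lie in $V$ for
$0\le n<m$, and set $A_u=L_{u_{m-1}}\cdots L_{u_0}$, so that $A_0=L^m$.
Then
\begin{align}
 |\cF^m(v)-\cF^m(u)|_Y\,&\le\,M^m|v-u|_Y\,,\label{it1}\\
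 |\cF^m(v)-\cF^m(u)-A_u(v-u)|_Y\,&\le\,M^{2m}|v-u|_Y^{1+p}\,,\label{it2}\\
 |\cF^m(u)|_Z\,&\le\,M^m|u|_Z\qquad\text{if }u\in Z\,.\label{it3}
\end{align}
\end{lemma}

\begin{proof}
Estimates \eqref{it1} and \eqref{it3} follow by iterating \eqref{lip} and
\eqref{T2}. The errors
$e_n=|v_n-u_n-L_{u_{n-1}}\cdots L_{u_0}(v-u)|_Y$ satisfy $e_0=0$ and
$e_{n+1}\le Me_n+M^{1+2n}|v-u|_Y^{1+p}$. Since $\sum_{n<m}M^n\le M^m$,
this gives \eqref{it2}.
\end{proof}

\begin{proposition}\label{prop:basic}
The operator $L$ is bounded on $B$, the limit \eqref{rF} exists,
$r(\cF)\ge r(L)$, and assertion {\rm(b)} of Theorem~\ref{thm:main} holds.
\end{proposition}

\begin{proof}
If $|u|_B\le a/3$, the elements $z_k$ of Lemma~\ref{lem:cut} lie in
$V\cap Z$. Hence
\[
 K(2^{-k},\cF(u))\,\le\,|\cF(u)-\cF(z_k)|_Y+2^{-k}|\cF(z_k)|_Z
 \,\le\,4MK(2^{-k},u)\,,
\]
and $|\cF(u)|_B\le4M|u|_B$. So $\cF^m$ is defined near the origin and
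$\Lambda_m\le(4M)^m$. As $\Lambda_{m+n}\le\Lambda_m\Lambda_n$, the limit
\eqref{rF} exists. By \eqref{it2}, for every $u\in B$,
\begin{equation}\label{weaklim}
 \mu^{-1}\cF^m(\mu u)\,\to\,L^mu\quad\text{in }Y\qquad
 \text{as }\mu\to0^+\,.
\end{equation}
Each $\kappa_k$ is continuous on $Y$, so Fatou's lemma gives
$|L^mu|_B\le\Lambda_m|u|_B$. Thus $L$ is bounded on $B$ and
$r(L)\le r(\cF)$.

Let $\rho_0>r(\cF)$, and choose $m$ with $\Lambda_m<\rho_0^m$. Then
$|\cF^m(u)|_B\le\rho_0^m|u|_B$ in a small ball. It follows that
$|u_n|_B\le C\rho_0^n|u_0|_B$ as long as the orbit stays in this ball. If
$r(\cF)<1$, we take $\rho_0<1$ and obtain exponential stability. If
$\rho>\max(1,r(\cF))$, we take $\rho_0<\rho$. The time spent in any fixed
ball tends to infinity as $u_0\to0$, so the lower bound in
Definition~\ref{def:ins} cannot hold.
\end{proof}

\begin{remark}
If $q<\infty$, the bound $\kappa_k(\cF(u))\le4M\kappa_k(u)$ and dominated
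convergence show that $L$ is the G\^ateaux derivative of $\cF$ in $B$.
\end{remark}

\section{Proof of the instability theorem}\label{sec:proof}

Throughout this section we fix $\rho>1$ and assume that \emph{the origin
is not exponentially unstable at rate $\rho$}. We shall prove that
$r(\cF)\le\rho$, which is assertion (a) of Theorem~\ref{thm:main}.

\subsection{A lower bound on escape times}

\begin{lemma}\label{lem:conf}
For every $\e\in(0,a]$ there exists $c(\e)\in(0,\e)$ with the following
property. If $m\ge0$ and $|u_0|_B\le c(\e)\rho^{-m}$, then
$|u_n|_B\le\e$ for $0\le n\le m$.
\end{lemma}

\begin{proof}
Suppose that this fails for some $\e$. For each $c\in(0,\e)$ there is
then an orbit with $|u_0|_B\le c\rho^{-m}$ which leaves the ball of
radius $\e$ for the first time at some $N\le m$. Choose
$j\in\{0,\dots,N\}$ minimizing $\rho^{-j}|u_j|_B$. Then
$|u_j|_B\le\rho^j|u_0|_B\le c$, and $u_j\ne0$ because $u_N\ne0$. Moreover
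$|u_{j+n}|_B\ge\rho^n|u_j|_B$ for $0\le n\le N-j$. Since $c$ is
arbitrary, the orbits issued from the points $u_j$ show that the origin
is exponentially unstable at rate $\rho$, a contradiction.
\end{proof}

\subsection{Linearization over logarithmic times}

The next estimate is the heart of the proof.

\begin{proposition}\label{prop:key}
There exist $C_*>0$ and $\gamma\in(0,a)$ such that, for all $m\ge1$ and
all $u$ with $|u|_B\le\gamma^m$, the iterate $\cF^m(u)$ is defined and
\begin{equation}\label{key}
 |\cF^m(u)-L^mu|_B\,\le\,C_*\,m\rho^m|u|_B\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $c=c(a)$ be given by Lemma~\ref{lem:conf}. Choose integers
$b_2\ge b_1\ge1$ such that
\begin{equation}\label{b12}
 2^{b_1\min(\sigma,1-\sigma)}\,\ge\,M\,,\qquad
 2^{\sigma pb_2}\,\ge\,M^22^{2\sigma b_1}\,.
\end{equation}
Given $m\ge1$, we set
\[
 G=\cF^m\,,\qquad W=\{u\in B:|u|_B\le c\rho^{-m}\}\,,\qquad
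 \ell=b_1m\,,\qquad k_0=b_2m\,.
\]
Orbits issued from $W$ stay in $V$ up to time $m$. Hence
Lemma~\ref{lem:iter} applies in $W$, and $|G|_B\le a\le1/2$ on $W$. The
constants below do not depend on $m$.

We first record that $G$ is almost affine at small scales. Let
$k\ge k_0$ and $0\le\theta\le1$. If $z$ and $z+h$ belong to $W$, and
$|h|_Y\le\theta\,2^{-\sigma(k-\ell)}$, then \eqref{it2} and \eqref{b12}
give
\begin{equation}\label{affine}
 \kappa_k\bigl(G(z+h)-G(z)-A_zh\bigr)\,\le\,
 \theta^{1+p}M^{2m}2^{\sigma\ell(1+p)}2^{-\sigma pk}\,\le\,\theta\,.
\end{equation}

\smallskip
\emph{Step 1: decomposition.} Fix $u$ with $0<|u|_B\le c\rho^{-m}/6$,
and fix $k\ge k_0$. Set
\[
 S_k\,=\,\sum_{|j-k|\le\ell}\kappa_j(u)\,>\,0\,.
\]
With the notation of Lemma~\ref{lem:cut}, let $z=z_{k-\ell}$,
$z'=z_{k+\ell}$ and $h=z'-z$. Both $z$ and $z'$ lie in $\frac12W$. The
long waves $z$ and the very short waves $u-z'$ contribute little at the
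scale $k$. Indeed, by \eqref{it3}, \eqref{it1}, \eqref{cut} and
\eqref{b12},
\begin{align}
 \kappa_k(G(z))\,&\le\,2M^m2^{-(1-\sigma)\ell}\kappa_{k-\ell}(u)
   \,\le\,2S_k\,,\label{long}\\
 \kappa_k(G(u)-G(z'))\,&\le\,2M^m2^{-\sigma\ell}\kappa_{k+\ell}(u)
   \,\le\,2S_k\,.\label{short}
\end{align}
As for $h$, the bounds \eqref{cut} and the monotonicity properties of $K$
give
\begin{equation}\label{hYZ}
 |h|_Y\,\le\,4\cdot2^{-\sigma(k-\ell)}\kappa_{k-\ell}(u)\,,\qquad
 |h|_Z\,\le\,4\cdot2^{(1-\sigma)(k+\ell)}\kappa_{k+\ell}(u)\,.
\end{equation}
Therefore
\[
 \kappa_j(h)\,\le\,\begin{cases}
 4\cdot2^{-\sigma(k-\ell-j)}\kappa_{k-\ell}(u)&\text{if }j<k-\ell\,,\\
 6\kappa_j(u)&\text{if }|j-k|\le\ell\,,\\
 4\cdot2^{-(1-\sigma)(j-k-\ell)}\kappa_{k+\ell}(u)&\text{if }j>k+\ell\,.
 \end{cases}
\]
Summing over $j$, we find $|h|_B\le C_\sigma S_k$, where $C_\sigma\ge6$
depends only on $\sigma$. Also, since $4\kappa_{k-\ell}(u)\le4|u|_B\le1$,
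we can apply \eqref{affine} with $\theta=4\kappa_{k-\ell}(u)$ to obtain
\begin{equation}\label{mid}
 \kappa_k\bigl(G(z')-G(z)-A_zh\bigr)\,\le\,4S_k\,.
\end{equation}

\smallskip
\emph{Step 2: amplification.} To estimate $A_zh$, we enlarge $h$ as much
as Lemma~\ref{lem:conf} allows. Let
\[
 \mu\,=\,\frac{c\rho^{-m}}{2C_\sigma S_k}\,.
\]
Then $\mu h\in\frac12W$, so $z+\mu h\in W$. By \eqref{hYZ},
$|\mu h|_Y\le4\mu S_k2^{-\sigma(k-\ell)}\le2^{-\sigma(k-\ell)}$. Applying
\eqref{affine} to $\mu h$ with $\theta=1$, we get
\[
 \mu\,\kappa_k(A_zh)\,\le\,|G(z+\mu h)|_B+|G(z)|_B+1\,\le\,2\,.
\]
Thus $\kappa_k(A_zh)\le4C_\sigma c^{-1}\rho^mS_k$. Adding \eqref{long},
\eqref{short} and \eqref{mid}, we conclude that
\begin{equation}\label{high}
 \kappa_k(G(u))\,\le\,C_1\rho^mS_k\qquad\text{for all }k\ge k_0\,,
\end{equation}
with $C_1=8+4C_\sigma/c$.

\smallskip
\emph{Step 3: summation.} The right-hand side of \eqref{high} is
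homogeneous of degree one in $u$. By \eqref{weaklim}, the same bound
therefore holds for $\kappa_k(L^mu)$. Hence
\[
 \bigl|\bigl(\kappa_k(G(u)-L^mu)\bigr)_{k\ge k_0}\bigr|_{\ell^q}
 \,\le\,2C_1(2\ell+1)\rho^m|u|_B\,.
\]
For $k<k_0$, we use \eqref{it2} at the origin:
\[
 \kappa_k(G(u)-L^mu)\,\le\,\bigl(2^{\sigma b_2}M^2\bigr)^m|u|_B^{1+p}\,.
\]
Let $\gamma=\min\{c/(6\rho),\,(2^{\sigma b_2}M^2)^{-1/p}\}$. If
$|u|_B\le\gamma^m$, then Step~1 applies, and each of these $k_0$ terms is
at most $|u|_B$. This proves \eqref{key} with $C_*=2C_1(2b_1+1)+b_2$.
\end{proof}

\subsection{Construction of an escaping orbit}

If $r(L)>\rho$, the error in \eqref{key} is exponentially small compared
with $r(L)^m$. We exploit this with time steps that shorten as the orbit
grows.

\begin{proposition}\label{prop:radius}
We have $r(L)\le\rho$.
\end{proposition}

\begin{proof}
Suppose that $r=r(L)>\rho$. Choose an integer $Q\ge1$ with
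$r^{-Q}\le\gamma$, and then $\eta>0$ such that
$\vartheta=(\rho/r)e^{2Q\eta}<1$. There is a constant $C_\eta$ such that
$|L^n|_{B\to B}\le C_\eta r^ne^{\eta n}$ for all $n\ge0$. Fix $i_0\ge0$
so large that
\begin{equation}\label{i0}
 3C_*C_\eta Q\sum_{i\ge i_0}2^i\vartheta^{2^i}\,\le\,\frac18\,,
\end{equation}
and set $\e=r^{-Q2^{i_0}}/48$, which is less than $a$.

Let $I\ge i_0$ be a large integer. We define times $0=n_0<\dots<n_J=N$ by
taking $Q$ steps of length $2^I$, then $Q$ steps of length $2^{I-1}$, and
so on, ending with $Q$ steps of length $2^{i_0}$. Thus
$N=Q(2^{I+1}-2^{i_0})$. Let $m_j=n_{j+1}-n_j$ and
$\delta=r^{-Q2^{I+1}}/3$, so that $\delta r^N=16\e$. The steps of length
$2^i$ fill the interval $[Q(2^{I+1}-2^{i+1}),\,Q(2^{I+1}-2^i)]$. Hence,
for $j<J$,
\begin{equation}\label{steps}
 3\delta r^{n_j}\,\le\,r^{-Qm_j}\,\le\,\gamma^{m_j}\,,\qquad
 N-n_j\,\le\,2Qm_j\,.
\end{equation}

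We claim that there exists $v\in B$ such that
\begin{equation}\label{approx}
 |L^nv|_B\le2r^n\quad\text{for }0\le n\le N\,,\qquad
 |L^Nv|_B\ge\tfrac14r^N\,.
\end{equation}
To see this, complexify $B$ with a norm satisfying
$\max(|v_1|_B,|v_2|_B)\le|v_1+iv_2|\le|v_1|_B+|v_2|_B$. A spectral value
$\zeta$ of $L$ with $|\zeta|=r$ lies on the boundary of the spectrum, so
it is an approximate eigenvalue. There is thus a unit vector $\tilde v$
with $|L^n\tilde v-\zeta^n\tilde v|\le r^n/2$ for all $n\le N$. Its real
part or its imaginary part satisfies \eqref{approx}.

Take $u_0=\delta v$. We show by induction on $j\le J$ that the orbit is
defined up to time $n_j$ and that
\begin{equation}\label{induc}
 |u_{n_j}-L^{n_j}u_0|_B\,\le\,\tfrac18\,\delta r^{n_j}\,.
\end{equation}
This is clear for $j=0$. Assume that it holds for all $j<j_*$, where
$j_*\le J$. For these $j$ we have
$|u_{n_j}|_B\le3\delta r^{n_j}\le\gamma^{m_j}$, by \eqref{approx} and
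\eqref{steps}, so Proposition~\ref{prop:key} applies to $u_{n_j}$ with
$m=m_j$. Writing $n=n_{j_*}$, we have
\[
 u_n-L^nu_0\,=\,\sum_{j<j_*}L^{n-n_{j+1}}
 \bigl(\cF^{m_j}(u_{n_j})-L^{m_j}u_{n_j}\bigr)\,.
\]
By \eqref{key} and \eqref{steps}, the norm of this sum is at most
\[
 \sum_{j<j_*}C_\eta r^{n-n_{j+1}}e^{2Q\eta m_j}\cdot
 C_*m_j\rho^{m_j}\cdot3\delta r^{n_j}
 \,=\,3C_*C_\eta\,\delta r^n\sum_{j<j_*}m_j\vartheta^{m_j}\,.
\]
In view of \eqref{i0}, this proves \eqref{induc} for $j=j_*$.

Taking $j=J$, we obtain $|u_N|_B\ge\delta r^N/8=2\e$, whereas
$|u_0|_B\le2\delta=32\e r^{-N}$. The number $\e$ does not depend on $I$,
and $N\to\infty$ as $I\to\infty$. Since $r>\rho$, this contradicts
Lemma~\ref{lem:conf} for large $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:key},
$\Lambda_m\le|L^m|_{B\to B}+C_*m\rho^m$. By
Proposition~\ref{prop:radius}, it follows that
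$r(\cF)\le\max(r(L),\rho)=\rho$. This proves (a), and the other
assertions are contained in Proposition~\ref{prop:basic}.
\end{proof}

\section{Hyperbolic systems and perfect fluids}\label{sec:pde}

We now prove Theorem~\ref{thm:pde}. Fix an integer $m>s$, and a number
$s_0$ with $d/2+1<s_0<s$. With $p=1-s_0/s$, Sobolev embedding and
interpolation give
\begin{equation}\label{interp}
 |h|_{W^{1,\infty}}\,\le\,C|h|_{H^{s_0}}\,\le\,
 C|h|_{L^2}^p|h|_{H^s}^{1-p}\,.
\end{equation}

\subsection{Symmetric hyperbolic systems}

We take $Y=L^2$ and $Z=H^m$, so that $B=(Y,Z)_{s/m,2}=H^s$ with
equivalent norms. We use two classical facts; see \cite{Ka},
\cite[Chapter~2]{Ma}, \cite{Me} and \cite[Chapter~16]{Tay}.

\begin{enumerate}[label=(\roman*),leftmargin=25pt]
\item If $|u_0|_{H^s}$ is small enough, \eqref{hyp} has a unique solution
in $C([0,1];H^s)\cap C^1([0,1];H^{s-1})$ with datum $u_0$, and
$|u(t)|_{H^s}\le C|u_0|_{H^s}$. If in addition $u_0\in H^m$, then
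$u(t)\in H^m$ and $|u(t)|_{H^m}\le C|u_0|_{H^m}$, with $C$ independent of
$u_0$.
\item Let $P=\partial_t+\sum G_j(t,x)\partial_j+H(t,x)$, where $H$ is
bounded, the $G_j$ are bounded and Lipschitz, and the $G_j$ admit a
bounded, Lipschitz, uniformly positive symmetrizer. Then the Cauchy
problem for $P$ is well posed in $C([0,1];L^2)$, and
\begin{equation}\label{friedrichs}
 |h(t)|_{L^2}\,\le\,C|h(0)|_{L^2}+C\int_0^t|Ph(t')|_{L^2}\dd t'\,,
\end{equation}
where $C$ depends only on the above bounds.
\end{enumerate}

By (i), the time-one map $\cF$ is defined on a small ball $V$ and
satisfies \eqref{T2}. To prove \eqref{T1}, write \eqref{hyp} as
$\partial_tu+\sum G_j(u)\partial_ju=g(u)$, where $G_j=A_0^{-1}A_j$,
$g=A_0^{-1}f$, and the dependence on $(t,x)$ is omitted. Let $u$ and $v$
be solutions with data in $V$. The linearized operator about $u$ is
\[
 P_uh\,=\,\partial_th+\sum_jG_j(u)\partial_jh
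 +\sum_j\bigl(G_j'(u)h\bigr)\partial_ju-g'(u)h\,,
\]
where primes denote derivatives with respect to $u$. Since $u$,
$\nabla u$ and $\partial_tu$ are uniformly bounded, (ii) applies to $P_u$
with the symmetrizer $A_0(u)$ and a uniform constant. We let $L_{u(0)}$
be the time-one map of the equation $P_uh=0$. In particular, $L_0$ is the
operator $L$ in the statement.

The difference $h=v-u$ satisfies
\begin{align*}
 P_uh\,=\,&-\sum_j\bigl(G_j(v)-G_j(u)\bigr)\partial_jh
 -\sum_j\bigl(G_j(v)-G_j(u)-G_j'(u)h\bigr)\partial_ju\\
 &+g(v)-g(u)-g'(u)h\,,
\end{align*}
so that
\begin{equation}\label{source}
 |P_uh|_{L^2}\,\le\,C|h|_{W^{1,\infty}}|h|_{L^2}\,.
\end{equation}
As $h$ is bounded in $H^s$, estimate \eqref{friedrichs} and Gronwall's
lemma first give $|h(t)|_{L^2}\le C|h(0)|_{L^2}$. Then \eqref{interp} and
\eqref{source} give $|P_uh|_{L^2}\le C|h(0)|_{L^2}^{1+p}$. We finally
apply \eqref{friedrichs} to the difference between $h$ and the solution
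of the homogeneous equation with the same datum, and obtain
\[
 |h(1)-L_{u(0)}h(0)|_{L^2}\,\le\,C|h(0)|_{L^2}^{1+p}\,.
\]
This is \eqref{T1}. So $\cF$ is tame, and Theorem~\ref{thm:main} applies.

\subsection{The Euler equations}

We take $Y=\Pi L^2(\Omega)$ and $Z=Y\cap H^m(\Omega)$. The projector
$\Pi$ is bounded on $L^2$ and on $H^m$, so $(Y,Z)_{s/m,2}=Y\cap H^s$.
Statement (i) holds for \eqref{euler} by the classical local theory
\cite{Te,KP}, \cite[Chapter~17]{Tay}. It rests on the energy inequality
\[
 \frac{\mathrm d}{\mathrm dt}|u|_{H^k}^2\,\le\,
 C\bigl(1+|u|_{W^{1,\infty}}\bigr)|u|_{H^k}^2\,,\qquad k=s,m\,.
\]
In a bounded domain the pressure term obeys this bound because the
pressure solves a Neumann problem whose boundary data contain no
derivative of $u$, see \cite{Te}.

The linearized operator about a solution $u$ is now
\[
 P_uh\,=\,\partial_th+\Pi\bigl((U+u)\cdot\nabla h+h\cdot\nabla(U+u)\bigr)\,.
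\]
The field $U+u$ is Lipschitz, divergence free and tangent to the
boundary. The transport term is thus skew-symmetric on $Y$, and the
linearized problem is well posed in $Y$ with the estimate
\eqref{friedrichs}. The difference $h$ of two solutions satisfies
$P_uh=-\Pi(h\cdot\nabla h)$, which gives \eqref{source}. The rest of the
argument is unchanged, and Theorem~\ref{thm:pde} is proved. \qed

\begin{remark}
The condition $r(L)>1$ holds if there is an unstable eigenvalue with an
eigenfunction in $H^s$, but no eigenvalue is needed. For steady Euler
flows on $\T^d$, the essential spectral radius in $H^s$ is given by a
Lyapunov exponent of the equations of geometric optics \cite{Sh}, so the
condition can often be checked along a single particle path.
\end{remark}

\section{Nonlinear stabilization in the energy norm}\label{sec:ex}

This section proves Theorem~\ref{thm:ex}. The mechanism is as follows.
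The unstable mode of $v=(v_+,v_-)$ feeds the component $w$, which is
compressed towards $x=0$. The compression lets the $L^2$ norm of $w$
decay while its $L^4$ norm grows. The resulting thin layer absorbs the
waves $v_\pm$ that cross it, and it forms before the unstable mode has
had time to grow much.

\subsection{The linearized system}

Let $X(\tau,y)$ be the flow of the equation $\xi'=-\sin\xi$ on $\R$, and
let $J=\partial_yX=\exp(-\int_0^\tau\cos X)$. The solution operator of
the linearized equation for $w$ is given by
\[
 \bigl(S(\tau)f\bigr)(X(\tau,y))\,=\,e^{-\tau/8}J(\tau,y)^{-1/2}f(y)\,.
\]
It preserves positivity, and $|S(\tau)f|_{L^2}=e^{-\tau/8}|f|_{L^2}$.
Differentiating the identity $\tan(X/2)=e^{-\tau}\tan(y/2)$, we find
\begin{equation}\label{J}
 J(\tau,y)\,\le\,2e^{-\tau}\qquad\text{for }|y|\le\pi/2\,,\ \tau\ge0\,.
\end{equation}

On the $k$-th Fourier mode, the linearized equation for $v$ has the
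matrix
\[
 \begin{pmatrix}-\lambda-2ik&2\lambda\\2\lambda&-\lambda+2ik\end{pmatrix}.
\]
For $k=0$ the eigenvalues are $\lambda$ and $-3\lambda$, with
eigenvectors $(1,1)$ and $(1,-1)$. For $k\ne0$ they are
$-\lambda\pm2i(k^2-\lambda^2)^{1/2}$, and the matrices are diagonalizable
uniformly in $k$. This proves the linear assertions of
Theorem~\ref{thm:ex}.

\subsection{Estimates along characteristics}

Consider a smooth solution of \eqref{ex}. Since $w^4\ge0$, integration
along characteristics shows that $|v(t)|_{L^\infty}$ grows at most
exponentially, and then so does $|w(t)|_{L^\infty}$. The system is
semilinear, so the solution is global. We set $\nu(t)=|v(t)|_{L^2}$. The
energy identity for $v$ gives
\begin{equation}\label{energy}
 \nu(t')\,\le\,e^{\lambda(t'-t)}\nu(t)\,,\qquad0\le t\le t'\,.
\end{equation}
Given an interval $[t_0,t_1]$, let
$R_\pm(y)=2\lambda\int_{t_0}^{t_1}|v_\mp(t,y\pm2t)|\dd t$. For
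$t_0\le t\le t'\le t_1$, Duhamel's formula gives
\begin{equation}\label{duhamel}
 |v_\pm(t',y\pm2t')|\,\le\,
 \exp\Bigl(-\int_t^{t'}w^4(\tau,y\pm2\tau)\dd\tau\Bigr)|v_\pm(t,y\pm2t)|
 +R_\pm(y)\,,
\end{equation}
and by Minkowski's inequality
\begin{equation}\label{R}
 |(R_+,R_-)|_{L^2}\,\le\,2\lambda\int_{t_0}^{t_1}\nu(t)\dd t\,.
\end{equation}

The characteristics of $w$ are transverse to those of $v_\pm$. Hence the
source term of $w$, integrated along any characteristic, sees the whole
$L^2$ norm of $v$.

\begin{lemma}\label{lem:trace}
Let $\xi'=-\sin\xi$, let $0\le t_1-t_0\le2\pi$, and set
$I=\int_{t_0}^{t_1}|v(t,\xi(t))|^2\dd t$. Then $I\le C\nu(t_0)^2$. If
$t_1-t_0=2\pi$, we also have
\begin{equation}\label{observe}
 \nu(t_1)\,\le\,(3I)^{1/2}+2\lambda\int_{t_0}^{t_1}\nu(t)\dd t\,.
\end{equation}
\end{lemma}

\begin{proof}
The functions $y_\pm(t)=\xi(t)\mp2t$ are monotone, with
$1\le|y_\pm'|\le3$. On $[t_0,t_1]$ they take each value modulo $2\pi$ at
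most four times. By \eqref{duhamel}, $|v_\pm(t,\xi(t))|$ is at most the
value of $|v_\pm(t_0,y\pm2t_0)|+R_\pm(y)$ at $y=y_\pm(t)$. Changing
variables from $t$ to $y$, and using \eqref{R} and \eqref{energy}, we get
$I\le C\nu(t_0)^2$.

If $t_1-t_0=2\pi$, then $y_\pm$ covers $\T$ exactly once on some
subinterval. For $y=y_\pm(t)$, estimate \eqref{duhamel} gives
$|v_\pm(t_1,y\pm2t_1)|\le|v_\pm(t,\xi(t))|+R_\pm(y)$. Taking $L^2$ norms
in $y$, and using $|y_\pm'|\le3$ and \eqref{R}, we obtain
\eqref{observe}.
\end{proof}

\subsection{Proof of the decay estimate}

Let $\delta=|u(0)|_{L^2}\in(0,1]$ and $K_0=24e^{2\pi}$. Let $T$ be the
first time at which $\nu(T)^2=K_0\delta e^{-T/8}$, with $T=\infty$ if
there is none. By \eqref{energy} we have $T>2\pi$, and by definition
\begin{equation}\label{before}
 \nu(t)\,\le\,(K_0\delta)^{1/2}e^{-t/16}\qquad\text{for }t\le T\,.
\end{equation}
In Steps 1--3 we assume that $T<\infty$, and we set
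$\alpha=\delta e^{-T/8}\le1$, so that $\nu(T)^2=K_0\alpha$.

\smallskip
\emph{Step 1: $w$ is positive on a large set at time $T$.} By
\eqref{before},
\[
 2\lambda\int_{T-2\pi}^T\nu(t)\dd t\,\le\,4\pi\lambda e^{\pi/8}\nu(T)
 \,\le\,\tfrac12\nu(T)\,.
\]
So \eqref{observe}, on the interval $[T-2\pi,T]$, gives
$I\ge\nu(T)^2/12$ along every characteristic of $w$. The source $|v|^2$
is nonnegative and $\frac12\cos x-\frac18\ge-1$. Therefore, at every
point of $\T$,
\[
 w(T)\,\ge\,S(T)w(0)+\tfrac1{12}e^{-2\pi}\nu(T)^2\,=\,S(T)w(0)+2\alpha\,.
\]
Since $|S(T)w(0)|_{L^2}\le\alpha$, the set where $S(T)w(0)<-\alpha$ has
measure at most $1$. Hence $w(T)\ge\alpha$ on a set
$E\subset[-\pi/2,\pi/2]$ of measure at least $\pi-1>2$. Using again the
sign of the source, we deduce that
\begin{equation}\label{layer}
 w(T+\tau,X(\tau,y))\,\ge\,\alpha e^{-\tau/8}J(\tau,y)^{-1/2}\,,\qquad
 y\in E+2\pi\Z\,,\ \tau\ge0\,.
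\end{equation}

\smallskip
\emph{Step 2: the layer becomes absorbing.} Let $x(\tau)=x_0\pm2\tau$,
and define $y(\tau)$ by $X(\tau,y(\tau))=x(\tau)$. Differentiation gives
$y'=(\pm2+\sin x(\tau))/J$, so $y$ is monotone and $|y'|\le3/J$. For
fixed $y_0$, the function $x(\tau)-X(\tau,y_0)$ is monotone with speed at
least $1$. Thus $y(\tau)$ takes every value modulo $2\pi$ on any interval
$[\tau_1,\tau_1+2\pi]$ with $\tau_1\ge0$. Let $\mathcal T$ be the set of
$\tau$ in this interval for which $y(\tau)\in E+2\pi\Z$. By \eqref{layer}
and \eqref{J},
\begin{align}
 \int_{\tau_1}^{\tau_1+2\pi}w^4(T+\tau,x(\tau))\dd\tau
 \,&\ge\,\alpha^4\int_{\mathcal T}e^{-\tau/2}J^{-2}\dd\tau
 \,\ge\,\frac{\alpha^4}3\int_{\mathcal T}e^{-\tau/2}J^{-1}|y'|\dd\tau\notag\\
 &\ge\,\frac{\alpha^4}6e^{\tau_1/2}|E|
 \,\ge\,\frac{\alpha^4}3e^{\tau_1/2}\,.\label{absorb}
\end{align}

\smallskip
\emph{Step 3: decay of $v$.} Define $\tau_*>0$ by
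$\alpha^4e^{\tau_*/2}=9$. For $t\ge T+\tau_*$, we apply \eqref{duhamel}
on $[t,t+2\pi]$. By \eqref{absorb}, \eqref{R} and \eqref{energy},
\[
 \nu(t+2\pi)\,\le\,\bigl(e^{-3}+4\pi\lambda e^{2\pi\lambda}\bigr)\nu(t)
 \,\le\,\tfrac12\nu(t)\,\le\,e^{-2\pi\lambda}\nu(t)\,.
\]
Together with \eqref{energy}, this gives
$\nu(T+\tau)\le C\nu(T)e^{2\lambda\tau_*}e^{-\lambda\tau}$ for all
$\tau\ge0$. Now $\nu(T)=(K_0\alpha)^{1/2}$ and
$e^{2\lambda\tau_*}=9^{1/16}\alpha^{-1/4}$. Hence
\[
 \nu(T+\tau)\,\le\,C\alpha^{1/4}e^{-\tau/64}
 \,=\,C\delta^{1/4}e^{-T/32}e^{-\tau/64}\,.
\]
Combining this with \eqref{before}, we obtain, whether or not $T$ is
finite,
\begin{equation}\label{vdecay}
 \nu(t)\,\le\,C\delta^{1/4}e^{-t/64}\qquad\text{for all }t\ge0\,.
\end{equation}

\smallskip
\emph{Step 4: decay of $w$.} Given $t>0$, let $t_n=\min(2\pi n,t)$. Then
\[
 w(t)\,=\,S(t)w(0)+\sum_{2\pi n<t}S(t-t_{n+1})W_n\,,\qquad
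 W_n\,=\,\int_{t_n}^{t_{n+1}}S(t_{n+1}-t')|v(t')|^2\dd t'\,.
\]
Lemma~\ref{lem:trace} gives $0\le W_n\le C\nu(t_n)^2$ pointwise. By
\eqref{vdecay},
\[
 |w(t)|_{L^2}\,\le\,\delta e^{-t/8}
 +C\delta^{1/2}\sum_{2\pi n<t}e^{-(t-t_n)/8}e^{-t_n/32}
 \,\le\,C\delta^{1/2}e^{-t/32}\,.
\]
With \eqref{vdecay}, this proves \eqref{decay} and completes the proof of
Theorem~\ref{thm:ex}. \qed

\section{Appendix: Destabilization of a linearly stable system}
\label{sec:app}

The inequality $r(\cF)\ge r(L)$ in Theorem~\ref{thm:main} can be strict.
Consider on $\T$ the symmetric hyperbolic system
\begin{equation}\label{app}
 \partial_tv_1=v_1-2v_2\,,\qquad
 \partial_tv_2+w\,\partial_xv_2=2v_1-2v_2\,,\qquad
 \partial_tw=-w\,.
\end{equation}

\begin{proposition}
For every $s>3/2$, the time-one map of \eqref{app} in $H^s$ satisfies
$r(L)=e^{-1/2}$ and $r(\cF)\ge e$. In particular, the origin is linearly
exponentially stable and nonlinearly exponentially unstable.
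\end{proposition}

\begin{proof}
The linearized system is an ordinary differential equation with
eigenvalues $-1$ and $(-1\pm i\sqrt7)/2$, so $r(L)=e^{-1/2}$. For
$\beta,\delta>0$ and integers $k\ge1$, system \eqref{app} has the
solutions $w=\beta e^{-t}$,
$v=\delta k^{-s}\operatorname{Re}(\phi(t)e^{ikx})$, where
\[
 \phi_1'=\phi_1-2\phi_2\,,\qquad
 \phi_2'=2\phi_1-(2+ik\beta e^{-t})\phi_2\,,\qquad\phi(0)=(1,0)\,.
\]
Fix $m\ge1$. Since $(|\phi|^2)'\le2|\phi|^2$, both $\phi$ and $\phi_1'$
are bounded on $[0,m]$, uniformly in $k$. An integration by parts in
\[
 \phi_2(t)\,=\,2\int_0^te^{-2(t-t')}
 e^{-ik\beta(e^{-t'}-e^{-t})}\phi_1(t')\dd t'
\]
shows that $\phi_2=O(1/k)$ on $[0,m]$, for fixed $\beta$. Hence
$\phi(m)\to(e^m,0)$ as $k\to\infty$. Taking $\beta=\delta^2$, and letting
first $k\to\infty$ and then $\delta\to0$, we find $\Lambda_m\ge e^m$ in
the $H^s$ norm. So $r(\cF)\ge e$, and instability follows from
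Theorems~\ref{thm:main} and~\ref{thm:pde}.
\end{proof}

\begin{thebibliography}{ABITZ}

\bibitem[ABITZ]{ABITZ} T. Alazard, N. Burq, M. Ifrim, D. Tataru and
C. Zuily, \emph{Nonlinear interpolation and the flow map of quasilinear
equations}, arXiv:2410.06909.

\bibitem[BGS]{BGS} C. Bardos, Y. Guo and W. Strauss, \emph{Stable and
unstable ideal plane flows}, Chinese Ann. Math. Ser. B 23 (2002),
149--164.

\bibitem[BL]{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation
Spaces}, Springer, 1976.

\bibitem[CN]{CN} J.-M. Coron and H.-M. Nguyen, \emph{Dissipative boundary
conditions for nonlinear 1-D hyperbolic systems: sharp conditions through
an approach via time-delay systems}, SIAM J. Math. Anal. 47 (2015),
2220--2240.

\bibitem[DK]{DK} Ju. L. Daleckii and M. G. Krein, \emph{Stability of
Solutions of Differential Equations in Banach Space}, Amer. Math. Soc.,
1974.

\bibitem[FSV]{FSV} S. Friedlander, W. Strauss and M. Vishik,
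\emph{Nonlinear instability in an ideal fluid}, Ann. Inst. H. Poincar\'e
Anal. Non Lin\'eaire 14 (1997), 187--209.

\bibitem[GTZ]{GTZ} Th. Gallay, B. Texier and K. Zumbrun, \emph{On
nonlinear stabilization of linearly unstable maps}, J. Nonlinear Sci. 27
(2017), 1641--1666; arXiv:1606.07573.

\bibitem[Gr]{Gr} E. Grenier, \emph{On the nonlinear instability of Euler
and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem[He]{He} D. Henry, \emph{Geometric Theory of Semilinear Parabolic
Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem[Ka]{Ka} T. Kato, \emph{The Cauchy problem for quasi-linear
symmetric hyperbolic systems}, Arch. Rational Mech. Anal. 58 (1975),
181--205.

\bibitem[KP]{KP} T. Kato and G. Ponce, \emph{Commutator estimates and the
Euler and Navier--Stokes equations}, Comm. Pure Appl. Math. 41 (1988),
891--907.

\bibitem[KL]{KL} G. Keller and C. Liverani, \emph{Stability of the
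spectrum for transfer operators}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 28
(1999), 141--152.

\bibitem[Ko]{Ko} H. Koch, \emph{Transport and instability for perfect
fluids}, Math. Ann. 323 (2002), 491--523.

\bibitem[Li]{Li} Z. Lin, \emph{Nonlinear instability of ideal plane
flows}, Int. Math. Res. Not. (2004), 2147--2178.

\bibitem[LWZ]{LWZ} Z. Lin, Y. Wang and C. Zeng, \emph{Unstable manifolds
of stratified Euler equations}, arXiv:2608.05370.

\bibitem[LZ]{LZ} Z. Lin and C. Zeng, \emph{Unstable manifolds of Euler
equations}, Comm. Pure Appl. Math. 66 (2013), 1803--1836.

\bibitem[Ma]{Ma} A. Majda, \emph{Compressible Fluid Flow and Systems of
Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem[Me]{Me} G. M\'etivier, \emph{Para-differential Calculus and
Applications to the Cauchy Problem for Nonlinear Systems}, Edizioni della
Normale, 2008.

\bibitem[RS1]{RS1} H. M. Rodrigues and J. Sol\`a-Morales, \emph{An
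example on Lyapunov stability and linearization}, J. Differential
Equations 269 (2020), 1349--1359.

\bibitem[RS2]{RS2} H. M. Rodrigues and J. Sol\`a-Morales, \emph{A new
example on Lyapunov stability}, arXiv:2011.02936.

\bibitem[SS]{SS} J. Shatah and W. Strauss, \emph{Spectral condition for
instability}, Contemp. Math. 255 (2000), 189--198.

\bibitem[SZ]{SZ} J. Shatah and C. Zeng, \emph{Invariant manifolds for
capillary waves and a class of quasilinear PDEs}, arXiv:2602.17844.

\bibitem[Sh]{Sh} R. Shvydkoy, \emph{The essential spectrum of advective
equations}, Comm. Math. Phys. 265 (2006), 507--545.

\bibitem[Sl]{Sl} V. E. Slyusarchuk, \emph{Problem of instability in the
first approximation}, Math. Notes 23 (1978), 398--399.

\bibitem[Ta]{Ta} L. Tartar, \emph{Interpolation non lin\'eaire et
r\'egularit\'e}, J. Funct. Anal. 9 (1972), 469--489.

\bibitem[Tay]{Tay} M. E. Taylor, \emph{Partial Differential Equations
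III: Nonlinear Equations}, 2nd ed., Springer, 2011.

\bibitem[Te]{Te} R. Temam, \emph{On the Euler equations of incompressible
perfect fluids}, J. Funct. Anal. 20 (1975), 32--43.

\bibitem[VF]{VF} M. Vishik and S. Friedlander, \emph{Nonlinear
instability in two dimensional ideal fluids: the case of a dominant
eigenvalue}, Comm. Math. Phys. 243 (2003), 261--273.

\bibitem[Yu]{Yu} V. I. Yudovich, \emph{Eleven great problems of
mathematical hydrodynamics}, Mosc. Math. J. 3 (2003), 711--737.

\end{thebibliography}

\end{document}
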